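\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage[T1]{fontenc}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{defin}[theo]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[theo]{Remark}

\newcommand{\Cb}{\mathbb C}
\newcommand{\Rb}{\mathbb R}
\newcommand{\Zb}{\mathbb Z}
\newcommand{\Rae}{\mathbb R_{\mathrm{an,exp}}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\noindent{\LARGE\textbf{Uniform non-oscillation of Fuchsian equations\\[1mm] and o-minimality}}
\vspace{0.6cm}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We determine which families of linear differential equations on the Riemann sphere, of bounded order and with boundedly many singular points, have uniformly non-oscillating solutions. The singular points may collide and the monodromy may vary. We show that non-oscillation is equivalent (a) to uniform definability of the solutions in the o-minimal structure $\Rae$ and (b) to a growth bound together with two spectral inequalities for the monodromy. For scalar equations, and for Fuchsian systems with bounded residues, the criterion is explicit in the coefficients and is decidable in semialgebraic families. As an application, we characterize the solutions of the Schlesinger equations whose wave functions are definable.
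\end{abstract}

\section{Introduction}

The search for uniform bounds on the zeros of solutions of Fuchsian systems
\begin{equation}\label{fuchs}
\frac{dY}{dz}=\sum_{i=1}^n\frac{A_i}{z-t_i}\,Y
\end{equation}
grew out of the infinitesimal Hilbert sixteenth problem. Its main difficulty is the collision of poles. Two singular points with real exponents may merge into one with non-real exponents, near which solutions behave like $\cos\log z$. Novikov and Yakovenko \cite{NY} excluded this by assuming that the monodromy along \emph{every} simple closed curve has all its eigenvalues on the unit circle. They bounded the number of zeros in a triangle in terms of $n$, the size of the system and $\sum\|A_i\|$, uniformly in the positions of the poles.

This hypothesis is very restrictive, and it is pointed out in \cite[Section 4]{BNY10} that it cannot be verified algebraically. The same paper replaces it by a condition on small loops, but only for algebraic isomonodromic families. When the monodromy varies, the explicit bounds of \cite{BY} blow up as the poles approach each other. The problem of singling out the noncompact classes of systems that admit uniform bounds is discussed in \cite[Section 2.4]{BNY11}.

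A parallel development took place in o-minimal geometry, where definability provides such bounds in any number of variables at once. Following the work \cite{BKT} on period maps, Bakker and Mullane \cite{BM} proved that the flat sections of a regular singular algebraic connection are definable in $\Rae$ if its local monodromies at infinity have unimodular eigenvalues. The converse is due to Esnault and Kerz \cite{EK}, and an effective version for quasi-unipotent connections to Binyamini \cite{Bin}. These theorems concern one flat connection. They do not apply to a family of equations with varying monodromy, which is not a flat connection on the total space.

Our goal is to give a necessary and sufficient condition for arbitrary families. Call a family non-oscillating if the real parts of its solutions have a uniformly bounded number of isolated zeros on line segments. We prove that this elementary property already implies uniform definability in $\Rae$, and we characterize both properties in terms of the monodromy. For systems (\ref{fuchs}) with bounded residues the answer is as follows. There must be a constant $L$ such that, whenever an annulus $r<|z-t_j|<R$ contains no pole,
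\begin{equation}\label{intro}
|\Im s|\,\log\frac Rr\le L\qquad\text{for all eigenvalues $s$ of }\sum_{|t_i-t_j|\le r}A_i .
\end{equation}
For real systems, (\ref{intro}) is also necessary and sufficient for a uniform bound on complex zeros, which is the quantity studied in \cite{NY}. For scalar equations we obtain a similar criterion with no a priori bound on the coefficients. Unlike those of \cite{NY,BNY10,BY,Bin}, our bounds are not effective.

The proof cuts the sphere into boundedly many discs and annuli, in the spirit of \cite{BN}. A solution is then described by its Fourier modes on the boundary circles, which satisfy a linear equation $(1-K)\Phi=0$ with compact $K$. Boundary equations of this type underlie the Fredholm determinant formulas for isomonodromic tau functions in \cite{GL16,GL17}. What we need is that $K$ depends holomorphically on finitely many parameters, and that these stay in a compact set under all degenerations. The differential equation does not enter this argument, so the result remains useful when its coefficients are unbounded. This is what happens near the movable poles of the Schlesinger equations.

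Section~\ref{sec_setup} introduces the spectral conditions and derives them from non-oscillation. Section~\ref{sec_glue} constructs the boundary equation and proves the general criterion, Theorem~\ref{thmain}. In Section~\ref{sec_coef} the criterion is rewritten in terms of the coefficients (Theorem~\ref{thcoef} and Corollary~\ref{cordec}). Section~\ref{sec_schl} treats isomonodromic deformations (Theorem~\ref{thschl}).

\section{Oscillation and monodromy}\label{sec_setup}

\subsection{Spectral conditions}

Fix integers $n\ge2$ and $N\ge1$. For a set $P\subset\Cb$ with $2\le|P|\le n$, put
\[
X=\Cb\setminus P,\qquad \delta(z)=\operatorname{dist}(z,P),\qquad |\gamma|=\int_\gamma\frac{|dz|}{\delta(z)},
\]
where $\gamma$ is a path in $X$. Since $\delta$ is $1$-Lipschitz, a path with $|\gamma|\le\log\frac54$ issuing from $x$ stays in the disc $|z-x|\le\delta(x)/4$. A \emph{gap} is an annulus $r<|z-p|<R$ contained in $X$, with $p\in P$ and $0<100r\le R<\infty$. Its \emph{modulus} is $m=\log(R/r)$.

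We consider locally constant sheaves $V$ of holomorphic functions on $X$, of rank at most $N$ over $\Cb$. A \emph{class} is an arbitrary set $\mathcal V$ of such pairs $(P,V)$. The solutions of a scalar linear equation form such a sheaf. To a system we attach the sheaf spanned by the entries of a fundamental matrix. This sheaf is a quotient of a sum of copies of the sheaf of vector solutions, and the latter embeds into a sum of copies of it. The two monodromies along any loop thus have the same set of eigenvalues.

\begin{defin}
A class $\mathcal V$ is \emph{non-oscillating} if there is a number $Q$ with the following property. For every $(P,V)\in\mathcal V$, every closed line segment in $X$ and every section $f$ of $V$ near it, $\Re f$ either vanishes identically on the segment or has at most $Q$ zeros there.
\end{defin}

\begin{defin}
A class $\mathcal V$ is \emph{moderate} if there is a number $L$ such that every $(P,V)\in\mathcal V$ satisfies the following conditions.
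\begin{itemize}
\item[\textup{(M0)}] In sectors of finite opening, each branch of a section is $O(|z-p|^{-L})$ as $z\to p\in P$ and $O(|z|^L)$ as $z\to\infty$. The implied constants may depend on the branch.
\item[\textup{(M1)}] The eigenvalues $\lambda$ of the monodromy along any closed path $\gamma$ satisfy $\bigl|\log|\lambda|\bigr|\le L|\gamma|$.
\item[\textup{(M2)}] The eigenvalues $\lambda$ of the monodromy around any gap of modulus $m$ satisfy $\bigl|\log|\lambda|\bigr|\le L/m$.
\end{itemize}
\end{defin}

Punctured neighborhoods of $p\in P$ and of $\infty$ contain gaps of arbitrarily large modulus. Hence (M2) forces the local monodromies to have unimodular eigenvalues.

\subsection{Definability}

The structure $\Rae$ is generated over the real field by the real exponential and by the restrictions of real analytic functions to compact boxes. It is o-minimal \cite{vdDM}. We use the following standard facts about o-minimal expansions of the real field \cite{vdD}. First order conditions, such as existence of a limit or validity of a differential equation, cut out definable sets. The members of a definable family of sets have a bounded number of connected components, and these components again form a definable family.

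\begin{defin}
A set of functions, each with its own domain, is \emph{uniformly definable} in a structure if their graphs all occur among the members of one definable family of sets.
\end{defin}

Note that the matrix exponential is definable in $\Rae$ on the set of matrices $W$ whose eigenvalues lie in a fixed strip $|\Im w|\le C$. Indeed, the Jordan decomposition of $W$ is a semialgebraic relation, and $e^w$ is definable on the strip.

\subsection{Consequences of non-oscillation}

Suppose that $\mathcal V$ is non-oscillating. If a section $f$ has no zeros on a segment, then
\begin{equation}\label{argvar}
\text{the values of a continuous branch of $\arg f$ on the segment differ by at most $\pi(Q+1)$,}
\end{equation}
since otherwise $\Re f$ would have more than $Q$ isolated zeros. This implies a doubling inequality of the kind studied in \cite{RY}.

\begin{lemma}\label{lemdoubling}
There is a constant $C=C(Q)>1$ such that every section $f$ on a disc $|z-x|<\delta(x)$ satisfies
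\[
\max_{|z-x|\le\delta(x)/2}|f|\le C\max_{|z-x|\le\delta(x)/8}|f| .
\]
\end{lemma}
\begin{proof}
Rescale the disc to the unit disc and assume $f\neq0$. Choose a square centered at $0$, of half-side between $0.6$ and $0.7$, with no zeros of $f$ on its boundary. By (\ref{argvar}) it contains $d\le2(Q+1)$ zeros. On the square write $f=be^g$, where $b$ is the monic polynomial with these zeros. Along a segment avoiding them, $\arg b$ changes by at most $\pi d$. Hence the values of $\Im g$ on the square differ by at most $3\pi(Q+1)$. By the Borel--Carath\'eodory inequality, $|g-g(0)|$ is bounded in terms of $Q$ on $|z|\le\frac12$. It remains to note that $|b|\le2^d$ on the unit disc, while $\max_{|z|\le1/8}|b|\ge8^{-d}$.
\end{proof}

\begin{prop}\label{propnec}
A non-oscillating class is moderate.
\end{prop}
\begin{proof}
For a germ $f$ at $x$, let $\mu(f)$ be the maximum of $|f|$ on $|z-x|\le\delta(x)/8$. If $|x'-x|\le\delta(x)/4$, the corresponding disc around $x'$ lies in $|z-x|\le\delta(x)/2$. By Lemma~\ref{lemdoubling}, continuation along a path $\gamma$ therefore multiplies $\mu(f)$ by at most $C^{1+5|\gamma|}$. Applying this to an eigenfunction of the monodromy and to high powers of $\gamma^{\pm1}$ gives (M1). A point of a sector at $p$ is reached from a fixed point by a path of length at most $\bigl|\log|z-p|\bigr|+O(1)$. At infinity the length is at most $2\log|z|+O(1)$. This gives (M0).

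Let $\lambda=e^{2\pi is}$ be an eigenvalue of the monodromy around a gap. Its eigenfunction is $f=(z-p)^sF$ with $F$ single-valued. The function $h=(z-p)f'/f$ is meromorphic in the gap and locally integrable. Its mean over a circle $|z-p|=\varrho$ free of zeros belongs to $s+\Zb$. On the other hand, $\Im h$ is the derivative of $\arg f$ with respect to $\log\varrho$ along rays. Let $r<r_1<r_2<R$. By Fubini's theorem, $\Im s\cdot\log(r_2/r_1)$ is the average over all rays of the increment of $\arg f$ from $\varrho=r_1$ to $\varrho=r_2$. Now (\ref{argvar}) yields $m|\Im s|\le\pi(Q+1)$, which is (M2).
\end{proof}

\section{Boundary equation and uniform definability}\label{sec_glue}

Let $(P,V)$ belong to a moderate class. In this section ``bounded'' means bounded by a constant depending only on $n$, $N$ and $L$. Treating each rank separately, we assume that $V$ has rank exactly $N$.

\subsection{Discs and annuli}

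For $p\in P$, list the distinct distances from $p$ to the points of $P\cup\{\infty\}$ as $0=d_0<d_1<\dots<d_{l+1}=\infty$. Call the annulus $d_i<|z-p|<d_{i+1}$ \emph{long} if $d_{i+1}>10^4d_i$. It then carries one or two \emph{annular charts}, with coordinates
\[
\zeta=\frac{10\,(z-p)}{d_{i+1}}\quad\text{if }d_{i+1}<\infty,\qquad\qquad \zeta=\frac{10\,d_i}{z-p}\quad\text{if }d_i>0 .
\]
For such a chart $e$ put $\kappa_e=100\,d_i/d_{i+1}\in[0,\frac1{100})$, so that the annulus is $\kappa_e/10<|\zeta_e|<10$. If $\kappa_e>0$, the other chart is denoted by $e^*$, and $\zeta_e\zeta_{e^*}=\kappa_e$. The \emph{core} of $e$ is the set $\sqrt{\kappa_e}\le|\zeta_e|\le\frac1{10}$, $\zeta_e\ne0$. The cores of a long annulus together fill the region $100\,d_i\le|z-p|\le d_{i+1}/100$ of $X$. Observe that
\begin{equation}\label{deltaann}
0.9\,|z-p|\le\delta(z)\le|z-p|\qquad\text{for }\ \kappa_e\le|\zeta_e|\le1 .
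\end{equation}
A \emph{disc chart} centered at $x\in X$ has coordinate $\zeta=10(z-x)/\delta(x)$ and core $|\zeta|\le\frac1{10}$. For charts of both kinds we refer to $|\zeta_e|=1$ as the unit circle of $e$. Put $\Lambda=2\cdot10^4$.

\begin{lemma}\label{lemcover}
The annular charts can be completed by boundedly many disc charts so that the cores cover $X$ and the following holds. If a point on the unit circle of some chart lies in the core of an annular chart $e$, then $|\zeta_e|\ge\Lambda^{-1}$ at this point.
\end{lemma}
\begin{proof}
Call $z$ \emph{$a$-thick} if there are $p\ne p'$ in $P$ with
\[
|z-p|\le a\,\delta(z),\qquad a^{-1}\delta(z)\le|p-p'|\le a\,\delta(z).
\]
A point outside all annular cores is $10^4$-thick, as one sees by taking for $p$ the nearest point of $P$. For given $p,p'$, the $a$-thick points satisfy $|z-p|\le a^2|p-p'|$ and $\delta(z)\ge|p-p'|/a$. Take $a=10^4$ and choose among these points a maximal subset with mutual distances at least $|p-p'|/(100a)$. It has bounded cardinality, and the cores of the disc charts centered at its points cover all the others. This gives the cover. The points on the unit circles of all charts are then $\Lambda$-thick.

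Let a $\Lambda$-thick point $z$ lie in the core of a chart $e$ of the annulus $d_i<|z-p_0|<d_{i+1}$, and put $\varrho=|z-p_0|$. By (\ref{deltaann}), one of the two points $p,p'$ is at a distance from $p_0$ between $0.45\varrho/\Lambda$ and $(2\Lambda+1)\varrho$. This distance is either at most $d_i$ or at least $d_{i+1}$. In both cases one of the coordinates of the annulus has modulus at least $\Lambda^{-1}$ at $z$. On the core of $e$ we have $|\zeta_e|\ge|\zeta_{e^*}|$, and the claim follows.
\end{proof}

Divide the unit circle of each chart $e$ into $2000$ equal arcs. Let $I$ be one of them, with midpoint $\zeta_e=\omega$, and let $z_I\in X$ be this midpoint. Choose a chart $e'=e'(I)$ whose core contains $z_I$, and put
\[
\varphi=\zeta_{e'}\circ\zeta_e^{-1},\qquad y=\varphi(\omega).
\]
The disc $|\zeta_e-\omega|\le\frac1{200}$ is contained in $|z-z_I|\le\delta(z_I)/100$. On this disc we therefore have $|\varphi|\le\frac14$ and, if $e'$ is annular,
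\begin{equation}\label{phibounds}
\Lambda^{-1}\le|y|\le\tfrac1{10},\qquad |\varphi/y-1|\le\tfrac14,\qquad |\kappa_{e'}/\varphi|\le\tfrac14 .
\end{equation}
Being a M\"obius map, $\varphi$ can be written as
\begin{equation}\label{moebius}
\varphi(\zeta)=y+\frac{\alpha(\zeta-\omega)}{1-\beta(\zeta-\omega)},\qquad |\alpha|\le50,\quad|\beta|\le200 .
\end{equation}
On $I$ itself, $|\beta(\zeta-\omega)|\le\frac12$.

\subsection{Bounded monodromy data}

Take $\zeta_e=1$ as the base point of the chart $e$, and let $V_e$ be the stalk of $V$ there. We need three kinds of paths between base points.
\begin{enumerate}
\item The unit circle of each annular chart, in both directions.
\item For each arc $I$, a path $\gamma_I$ from the base point of $e$ to that of $e'$. It follows the unit circle of $e$ to $z_I$. If $e'$ is a disc, it continues along a straight line. Otherwise it runs radially to the unit circle of $e'$ and then along this circle. Neither circular part makes a full turn.
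\item For each pair $e,e^*$, the segment $\kappa_e\le\zeta_e\le1$, in both directions.
\end{enumerate}
By (\ref{deltaann}) and (\ref{phibounds}), the paths of the first two kinds have bounded length. Those of the third kind have length at most $2\log(1/\kappa_e)$.

\begin{lemma}\label{lemnorm}
There are Hermitian norms on the spaces $V_e$ for which continuation along each of these paths $\gamma$ has norm at most $2\sqrt N e^{L|\gamma|}$.
\end{lemma}
\begin{proof}
Let $T_\gamma$ be $e^{-L|\gamma|}$ times the continuation along $\gamma$, extended by zero to an operator on $\bigoplus_eV_e$. A product of such operators is either nilpotent or corresponds to a closed path. By (M1), its spectral radius is at most $1$. The Berger--Wang theorem \cite{BW} states that, for a finite set of matrices, the maximal norm and the maximal spectral radius of products of length $k$ have the same exponential growth rate. Hence
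\[
\|v\|_*=\sup_{k\ge0}\,2^{-k}\max_{\gamma_1,\dots,\gamma_k}\|T_{\gamma_1}\cdots T_{\gamma_k}v\|
\]
is finite. It is a norm, and $\|T_\gamma v\|_*\le2\|v\|_*$. By John's theorem, its restriction to each $V_e$ is within a factor $\sqrt N$ of a Hermitian norm.
\end{proof}

Let $f_e$ be the row vector formed by an orthonormal basis of $V_e$. In an annular chart, counterclockwise continuation sends $f_e$ to $f_eM_e$, where $M_e^{\pm1}$ are bounded. Some ray from the origin is at angular distance at least $\pi/N$ from the spectrum of $M_e$. Use it as a branch cut to define $\Theta_e=\frac1{2\pi i}\log M_e$. This matrix is bounded: it is given by the Cauchy integral over a contour that stays away from the spectrum, and there the resolvent is bounded by Cramer's rule. We have
\begin{equation}\label{floquet}
f_e=F_e(\zeta_e)\,\zeta_e^{\Theta_e},
\end{equation}
where $F_e$ is single-valued and holomorphic in the annulus. For a disc chart we put $\Theta_e=0$ and $F_e=f_e$.

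For a pair $e,e^*$ the logarithms must be chosen together. Let $f_{e^*}C$ be the continuation of $f_e$ along the segment. Then $M_{e^*}^{-1}=CM_eC^{-1}$. Having chosen $\Theta_e$, we put $\Theta_{e^*}=-C\Theta_eC^{-1}$. Although $C$ need not be bounded, $\Theta_{e^*}$ is bounded, because it equals $-\frac1{2\pi i}\log M_{e^*}^{-1}$ for the same branch of the logarithm. Comparing the two formulas (\ref{floquet}) gives
\begin{equation}\label{neck}
F_e(\zeta)=F_{e^*}(\kappa_e/\zeta)\,g_e,\qquad g_e=C\kappa_e^{-\Theta_e},\qquad g_{e^*}=g_e^{-1}.
\end{equation}
By Lemma~\ref{lemnorm} and since $\kappa_e<\frac1{100}$, there is an integer $k=k(n,N,L)\geq1$ such that
\[
a_e:=\kappa_e^k\,g_e\qquad\text{satisfies}\qquad\|a_e\|\le1
\]
for every annular chart with $\kappa_e>0$. If $\kappa_e=0$, we put $a_e=0$. In this case $F_e$ is meromorphic at $\zeta=0$ by (M0), and after enlarging $k$ its pole has order less than $k$.

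\subsection{Boundary values}

Let $H_e\subset L^2(S^1)\otimes\Cb^N$ be the closed span of the Fourier modes $\zeta^j$, with $j>-k$ for annular charts and $j\ge0$ for discs. Put $H=\bigoplus_eH_e$. Let $\Phi_e=\sum_j\Phi_{e,j}\zeta^j$ be the orthogonal projection of $F_e$ to $H_e$, and let $\Phi=(\Phi_e)\in H$.

The remaining modes of $F_e$ are recovered from (\ref{neck}). Indeed, for $j\ge k$ the coefficient of $\zeta^{-j}$ in $F_e$ equals $\kappa_e^j\Phi_{e^*,j}\,g_e$. Therefore
\begin{equation}\label{recover}
F_e(\zeta)=(R_e\Phi)(\zeta):=\Phi_e(\zeta)+\zeta^{-k}\sum_{j\ge k}\Bigl(\frac{\kappa_e}{\zeta}\Bigr)^{j-k}\Phi_{e^*,j}\,a_e .
\end{equation}
The second term is absent for discs and when $\kappa_e=0$.

Continuation along $\gamma_I$ sends $f_e$ to $f_{e'}C_I$, with $C_I$ bounded. By (\ref{floquet}) and (\ref{recover}), on the arc $I$ we have
\begin{equation}\label{arc}
F_e(\zeta)=(R_{e'}\Phi)\bigl(\varphi(\zeta)\bigr)\,\Bigl(\frac{\varphi(\zeta)}y\Bigr)^{\Theta_{e'}}B_I\,\Bigl(\frac\zeta\omega\Bigr)^{-\Theta_e},\qquad B_I=y^{\Theta_{e'}}C_I\,\omega^{-\Theta_e}.
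\end{equation}
The powers of $\varphi/y$ and $\zeta/\omega$ are principal values, those of $y$ and $\omega$ are determined by $\gamma_I$, and powers attached to disc charts are omitted. The matrix $B_I$ is bounded by (\ref{phibounds}).

The right side of (\ref{arc}) makes sense for every $\Phi\in H$. Assembling these expressions over all arcs and projecting to the spaces $H_e$, we obtain a linear operator $K(u)$ on $H$ such that the boundary values satisfy
\begin{equation}\label{fixed}
\bigl(1-K(u)\bigr)\Phi=0,\qquad u=\bigl(\kappa_e,a_e,\Theta_e;\ y_I,\alpha_I,\beta_I,B_I\bigr).
\end{equation}
Besides $u$, this operator depends only on the list of charts with their kinds, the pairing $e\mapsto e^*$ and the map $I\mapsto e'(I)$. There are finitely many such combinatorial types, and we fix one of them.

\subsection{Reduction to finitely many modes}

Regard the components of $u$ as independent complex variables. Let $\Omega$ be the open set of those $u$ for which, on each closed arc $I$, the function (\ref{moebius}) satisfies $|\beta(\zeta-\omega)|<1$ and $|\varphi|<\frac12$, and, if $e'$ is annular,
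\[
y\neq0,\qquad|\varphi/y-1|<\tfrac12,\qquad|\kappa_{e'}/\varphi|<\tfrac12 .
\]
The preceding estimates show that all values of $u$ coming from our class lie in one compact subset of $\Omega$. Choose a relatively compact open neighborhood $\Omega'\subset\Omega$ of this subset.

Let $K_j(u)$ be the composition of $K(u)$ with the projection to the modes of index $j$. By (\ref{recover}) and (\ref{arc}), it is holomorphic in $u$, and its norm is $O(2^{-j})$ uniformly on $\Omega'$. Choose $\nu$ so that $K_{>\nu}=\sum_{j>\nu}K_j$ has norm at most $\frac12$ on $\Omega'$. Then (\ref{fixed}) implies
\begin{equation}\label{finite}
\Phi=\Sigma(u)\,x,\qquad \Sigma(u)=\bigl(1-K_{>\nu}(u)\bigr)^{-1}\sum_{j\le\nu}K_j(u).
\end{equation}
Here $x$ is the finite-dimensional vector of modes of $\Phi$ with $j\le\nu$, and $\Sigma$ is holomorphic on $\Omega'$. We do not need to know which pairs $(u,x)$ actually occur.

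Substitute (\ref{finite}) into (\ref{recover}). The two series
\[
\zeta^k\,\bigl(\Sigma(u)x\bigr)_e(\zeta),\qquad\quad \sum_{j\ge k}w^{j-k}\bigl(\Sigma(u)x\bigr)_{e^*,j}
\]
are linear in $x$, with coefficients holomorphic for $u\in\Omega'$ and $|\zeta|,|w|<1$. On the core we need them only for $u$ in a compact set and for $|\zeta|\le\frac1{10}$, $|w|=|\kappa_e/\zeta|\le\frac1{10}$. There they are definable in $\Rae$. Thus the restrictions of the functions $F_e$ to the cores are uniformly definable.

It remains to treat the factor $\zeta^{\Theta_e}$, and this is where (M2) is used. Split each annular core into the two halves $0\le\arg\zeta\le\pi$ and $-\pi\le\arg\zeta\le0$. Let $s$ be an eigenvalue of $\Theta_e$. If $\kappa_e=0$, then $s$ is real. If $\kappa_e>0$, then
\[
2\pi|\Im s|\le\frac L{\log(100/\kappa_e)},\qquad\quad \bigl|\log|\zeta|\bigr|\le\tfrac12\log\frac1{\kappa_e}\quad\text{on the core}.
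\]
In both cases $\Im(s\log\zeta)$ is bounded on each half. Hence $\exp(\Theta_e\log\zeta)$ is the value of a fixed definable function.

We have covered $X$ by boundedly many simply connected semialgebraic \emph{pieces}, namely disc cores and halves of annular cores. The sections of $V$ over the pieces are linear combinations of the entries of (\ref{floquet}), and so they are uniformly definable in $\Rae$. This leads to the main result.

\begin{theo}\label{thmain}
For a class $\mathcal V$ of pairs $(P,V)$ with $|P|\le n$ and $\operatorname{rank}V\le N$, the following are equivalent.
\begin{itemize}
\item[\textup{(a)}] $\mathcal V$ is moderate.
\item[\textup{(b)}] For every $\Rae$-definable family of open subsets of $\Cb$, the sections of the sheaves $V$ over those members $U$ that lie in $X$ are uniformly definable in $\Rae$.
\item[\textup{(c)}] The sections of the sheaves $V$ over open triangles in $X$ are uniformly definable in some o-minimal expansion of the real field.
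\item[\textup{(d)}] $\mathcal V$ is non-oscillating.
\end{itemize}
\end{theo}
\begin{proof}
Assume (a), and let $f$ be a section over $U$. For each piece $W$, the set $U\cap W$ has boundedly many components, and they belong to a definable family. On each of them $f$ is the restriction of a section over $W$. The graph of $f$ is thus a union of boundedly many members of a definable family, which proves (b). Clearly (b) implies (c).

Assume (c). A closed segment in $X$ lies in an open triangle in $X$. The zero set of $\Re f$ on the segment therefore has a bounded number of components. By analyticity it is either finite or the whole segment, which proves (d). Finally, (d) implies (a) by Proposition~\ref{propnec}.
\end{proof}

\begin{rmk}\label{rmkzeros}
By (b), nonzero sections in a moderate class have boundedly many complex zeros in any triangle. The same holds for the isolated solutions of any system of polynomial equations of bounded size and degree in several such sections, their complex conjugates and their arguments. A bound on complex zeros alone does not imply moderateness. The nonzero functions $a+bz^{1+i}$ have at most one zero in a triangle avoiding $0$, whereas $\Re z^{1+i}=z\cos\log z$ oscillates on the positive axis. For real systems, see Theorem~\ref{thcoef}.
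\end{rmk}

\begin{rmk}
Condition (M1) does not follow from the other two. Take $P=\{0,1,2,3\}$ and let $V$ be spanned by $\exp\bigl(\pm c\int dz/\sqrt{z(z-1)(z-2)(z-3)}\bigr)$. The class obtained as $c\to\infty$ satisfies (M0) and (M2), but it is oscillating.
\end{rmk}

\section{Criteria in terms of the coefficients}\label{sec_coef}

\subsection{Exponents of a gap}

We now consider $N\times N$ systems (\ref{fuchs}), with $P=\{t_1,\dots,t_n\}$, and scalar equations
\begin{equation}\label{scalar}
y^{(N)}+a_1(z)y^{(N-1)}+\dots+a_N(z)y=0
\end{equation}
with coefficients holomorphic on $X$. Their \emph{heights} are, respectively,
\[
\sum_{i}\|A_i\|\qquad\text{and}\qquad\sup_{z\in X}\max_j\,\delta(z)^j|a_j(z)| .
\]
The height of (\ref{scalar}) is finite exactly when the equation is Fuchsian.

In a gap centered at $p$, put $\xi=z-p$. Both equations take the form
\begin{equation}\label{euler}
\xi\,\frac{d\mathbf y}{d\xi}=B(\xi)\,\mathbf y,
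\end{equation}
where $\mathbf y=(\xi^jy^{(j)})_{0\le j<N}$ in the scalar case. Let $B_0$ be the constant term of the Laurent series of $B$. We call its eigenvalues the \emph{exponents of the gap}. For (\ref{fuchs}), $B_0$ is the sum of the residues $A_i$ at the poles enclosed by the gap. For (\ref{scalar}), the exponents are the roots of
\[
\sum_{j=0}^Nc_j\,s(s-1)\cdots(s-N+j+1),\qquad c_0=1,\quad c_j=\sum_{p'\in P,\ |p'-p|\le r}\operatorname{Res}_{p'}\,(z-p)^{j-1}a_j(z).
\]
We are going to compare (M2) with the following condition on a class.
\begin{itemize}
\item[(S)] The products $m\,|\Im s|$, where $s$ is an exponent of a gap of modulus $m$, are uniformly bounded.
\end{itemize}

Suppose that the height is bounded. Below, constants depend only on this bound and on $N$. For $2r\le|\xi|\le R/2$ we have $\delta\ge|\xi|/2$, so that $B$ is bounded there. Cauchy's estimates for its Laurent coefficients give
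\begin{equation}\label{laurent}
\|B(\xi)-B_0\|\le Ce^{-m/4}\qquad\text{for }\ |\xi|=\sqrt{rR}\,e^{\tau},\quad|\tau|\le m/4 .
\end{equation}

\begin{lemma}\label{lemheight}
A class of bounded height satisfies \textup{(M0)} and \textup{(M1)}. It satisfies \textup{(M2)} if and only if it satisfies \textup{(S)}.
\end{lemma}
\begin{proof}
Let $\mathbf v$ be a vector solution of (\ref{fuchs}), or the vector $(\delta^jy^{(j)})_{0\le j<N}$ for a solution of (\ref{scalar}). Along any path, $\|d\mathbf v\|\le C\|\mathbf v\|\,|dz|/\delta$. Hence continuation along $\gamma$ multiplies $\|\mathbf v\|$ by at most $e^{C|\gamma|}$. This gives (M0) and (M1) as in Proposition~\ref{propnec}.

By (\ref{laurent}), the monodromy of (\ref{euler}) along $|\xi|=\sqrt{rR}$ is $M=e^{2\pi iB_0}+O(e^{-m/4})$. Both matrices and their inverses are bounded. The characteristic polynomial of either one is $O(e^{-m/4})$ at the eigenvalues of the other. So each eigenvalue of one is within $O(e^{-m/(4N)})$ of an eigenvalue of the other, and
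\[
\max_\lambda\bigl|\log|\lambda|\bigr|=2\pi\max_s|\Im s|+O\bigl(e^{-m/(4N)}\bigr).
\]
The error term remains bounded after multiplication by $m$.
\end{proof}

\subsection{Explicit criterion}

For scalar equations the bound on the height turns out to be necessary, and we obtain a complete description.

\begin{theo}\label{thcoef}
Fix $n$ and $N$.
\begin{itemize}
\item[\textup{(i)}] A class of scalar equations \textup{(\ref{scalar})} has the equivalent properties of Theorem~\ref{thmain} if and only if it has bounded height and satisfies \textup{(S)}.
\item[\textup{(ii)}] A class of systems \textup{(\ref{fuchs})} of bounded height has these properties if and only if it satisfies \textup{(S)}.
\item[\textup{(iii)}] If in \textup{(ii)} all $t_i$ and $A_i$ are real, then \textup{(S)} holds if and only if the nonzero linear combinations of the entries of $Y$ have a uniformly bounded number of complex zeros in triangles contained in $X$.
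\end{itemize}
\end{theo}
\begin{proof}
Part (ii) follows from Theorem~\ref{thmain} and Lemma~\ref{lemheight}. For (i), it remains to show that a non-oscillating class has bounded height. Otherwise there is a sequence of equations and points $x$ along which $\max_j\delta(x)^j|a_j(x)|\to\infty$. Rescale each disc $|z-x|<\delta(x)$ to the unit disc, and choose a basis of solutions orthonormal in $L^2(|z|<\frac14)$. By Lemma~\ref{lemdoubling}, these solutions are uniformly bounded on $|z|\le\frac12$. Along a subsequence they converge to orthonormal holomorphic functions on $|z|<\frac12$, whose Wronskian is not identically zero. The Wronskians in the sequence have no zeros, so neither has their limit, by Hurwitz's theorem. The rescaled coefficients $\delta(x)^ja_j(x)$ are ratios of determinants of derivatives at $0$, with the Wronskian as denominator. They therefore converge, which is a contradiction.

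In (iii), sufficiency follows from (ii) and Remark~\ref{rmkzeros}. For necessity, the exponents are bounded, so we may assume that $m$ is large. Let $B_0v=sv$, with $v$ normalized so that its largest component is $v_l=1$. On the real segment $\xi=\sqrt{rR}\,e^\tau$ consider the solution of (\ref{euler}) equal to $v$ at $\tau=0$. By (\ref{laurent}) and Gronwall's inequality,
\[
\|\mathbf y-e^{s\tau}v\|\le Ce^{C|\tau|-m/4}.
\]
For $|\tau|\le\varepsilon m$, with a small fixed $\varepsilon>0$, the right side is at most $\frac12|e^{s\tau}|$. Hence $\Re\mathbf y_l$ has at least $2\varepsilon m|\Im s|/\pi-2$ zeros on this segment, and it equals $1$ at $\tau=0$. Since the system is real, $\Re\mathbf y$ is the restriction of a solution. A bound on the number of zeros thus gives (S).
\end{proof}

Gaps require $R\ge100r$, but for bounded residues the inequality (\ref{intro}) is automatic on thinner annuli. So (S) is the condition announced in the Introduction.

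Call a class \emph{semialgebraic} if the points of $P$ and the coefficients of the equations, written as rational functions of bounded degree, are semialgebraic functions on a semialgebraic parameter set. We assume that all these data are defined over the real algebraic numbers.

\begin{cor}\label{cordec}
It is decidable whether a semialgebraic class of scalar equations, or of systems \textup{(\ref{fuchs})} of bounded height, is non-oscillating.
\end{cor}
\begin{proof}
Boundedness of the height is a first order statement about the real field. Suppose that it holds. Let $\phi(\varepsilon)$ be the supremum of $|\Im s|$ over the exponents of all gaps with $r/R\le\varepsilon$. This function is bounded and semialgebraic. If it tends to $0$ as $\varepsilon\to0$, it is $O(\varepsilon^c)$ for some $c>0$. Hence (S) is equivalent to $\phi(\varepsilon)\to0$, which is again a first order statement. Both statements are decidable by the Tarski--Seidenberg theorem.
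\end{proof}

\begin{rmk}
Condition (S) holds whenever all partial sums of the residues have real spectrum. For instance, systems with Hermitian residues of bounded norm admit a bound on zeros that is independent of the positions of the poles. It is not enough that the individual residues have real spectrum. For $t=(0,\varepsilon,1)$ and
\[
A_1=\begin{pmatrix}0&1\\0&0\end{pmatrix},\qquad A_3=-A_2=\begin{pmatrix}0&0\\1&0\end{pmatrix},
\]
all residues are nilpotent, including the one at infinity. But $A_1+A_2$ has eigenvalues $\pm i$, so the number of zeros is unbounded as $\varepsilon\to0$.
\end{rmk}

\begin{rmk}
The simple loop condition of \cite{NY} implies (M2). The existence of the bound in \cite[Theorem 1]{NY} is therefore a special case of Lemma~\ref{lemheight} and Theorem~\ref{thmain}.
\end{rmk}

\section{Schlesinger equations}\label{sec_schl}

\subsection{Wave functions}

The Schlesinger equations
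\begin{equation}\label{schl}
dA_i=-\sum_{j\ne i}[A_i,A_j]\,d\log(t_i-t_j)
\end{equation}
are the compatibility conditions of the system
\begin{equation}\label{wave}
dY=\sum_iA_i\,d\log(z-t_i)\;Y .
\end{equation}
For $N=2$ and $n=3$ they reduce to Painlev\'e VI. They preserve the eigenvalues of each $A_i$ and of $\sum A_i$. Every local solution extends meromorphically to the universal cover of the space of configurations of distinct points \cite{Mal}. We work on the convex chamber
\[
T=\{t\in\Cb^n:\ \Im t_1<\dots<\Im t_n\}
\]
and denote the polar set of a solution by $Z\subset T$. A \emph{branch} of a solution is any solution on $T$ obtained from it by analytic continuation and renumbering of the pairs $(t_i,A_i)$.

For $t\in T$, let $U_t$ be the plane cut along the $n$ disjoint rays $t_i+\Rb_{\le0}$. Consider triples $(t,A,Y)$, where $Y$ is a fundamental matrix of (\ref{fuchs}) on $U_t$. The boundary values of $Y$ on the cuts are related by constant jump matrices, $Y_+=Y_-M_i$. Write $(t,A,Y)\sim(t^0,A^0,Y^0)$ if
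\begin{enumerate}
\item $Y$ and $Y^0$ have the same jump matrices;
\item for each $i$, the matrix $Y(t_i+\xi)\,Y^0(t_i^0+\xi)^{-1}$ has an invertible limit as $\xi\to0^+$;
\item $Y(z)\,Y^0(z)^{-1}\to1$ as $z\to+\infty$.
\end{enumerate}

\begin{lemma}\label{lemiso}
Let $A(t)$ solve \textup{(\ref{schl})}, let $t^0,t\in T\setminus Z$, and let $(t^0,A(t^0),Y^0)$ be a triple. There is exactly one triple over $t$ related to it by $\sim$. It is obtained by integrating \textup{(\ref{schl})} and \textup{(\ref{wave})} along any path from $t^0$ to $t$ in $T\setminus Z$.
\end{lemma}
\begin{proof}
Integration of (\ref{wave}) preserves the jumps. At fixed $\xi$, the matrix $Y(t_i+\xi)$ satisfies a linear equation in $t$ with coefficient
\[
\sum_{j\ne i}A_j\,\frac{dt_i-dt_j}{\xi+t_i-t_j},
\]
which is regular at $\xi=0$. At fixed $z$, the coefficient in (\ref{wave}) is $O(1/z)$. This proves the three conditions. If $Y$ and $Y'$ both satisfy them, then $Y'Y^{-1}$ has no jumps and has polynomial growth at the singular points. It is therefore rational. By conditions 2 and 3, it has no poles and equals $1$.
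\end{proof}

In particular, $Y(z,t)$ is single-valued for $t\in T\setminus Z$ and $z\in U_t$. We call it a \emph{wave function} of the solution.

\subsection{Definable solutions}

The residues $A_i(t)$ are unbounded near $Z$, and the connection (\ref{wave}) is in general transcendental. Neither \cite{NY} nor \cite{BM} applies to it, but conditions (M0)--(M2) can still be checked. We say that a solution has \emph{unimodular simple loops} if the monodromy of (\ref{fuchs}) along every simple closed curve has all its eigenvalues on the unit circle.

\begin{theo}\label{thschl}
Fix $n$ and $N$.
\begin{itemize}
\item[\textup{(i)}] Given $L\ge1$, consider all solutions of \textup{(\ref{schl})} on $T$ with unimodular simple loops such that the eigenvalues of the $A_i$ and of $\sum A_i$ have modulus at most $L$, together with wave functions satisfying $\|M_i^{\pm1}\|\le L$. The functions $A(t)$ and $Y(z,t)$ so obtained are uniformly definable in $\Rae$.
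\item[\textup{(ii)}] A solution has unimodular simple loops if and only if each of its branches has a wave function definable in some o-minimal expansion of the real field.
\end{itemize}
\end{theo}
\begin{proof}
(i) Consider the class of systems (\ref{fuchs}) given by all these solutions at all points $t\in T\setminus Z$. The bound on the eigenvalues gives (M0), and the assumption on simple loops gives (M2). A closed path $\gamma$ splits into at most $1+5|\gamma|$ parts, each contained in a disc in $X$. Replace them by chords in general position. Each chord crosses each cut at most once, so the monodromy matrix along $\gamma$ has norm at most $L^{n(1+5|\gamma|)}$. Applying this to high powers of $\gamma^{\pm1}$ gives (M1).

By Theorem~\ref{thmain}, there is a definable family of matrix functions $Y_u$ containing all the functions $Y(\cdot,t)$ on $U_t$. The condition that $(t,A,Y_u)$ is a triple is first order in $(t,A,u)$, and so is the relation $\sim$. For one of our solutions choose an initial triple $(t^0,A^0,Y_{u^0})$, and form the set
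\[
G=\bigl\{(t,A,z,Y_u(z)):\ (t,A,Y_u)\sim(t^0,A^0,Y_{u^0}),\ z\in U_t\bigr\}.
\]
These sets belong to a definable family with parameters $(t^0,A^0,u^0)$. By Lemma~\ref{lemiso}, the part of $G$ over $T\setminus Z$ is the graph of $(A(t),Y(z,t))$. Finally, $T\setminus Z$ is itself uniformly definable. It consists of the points having a neighborhood over which the coordinate $A$ is bounded on $G$.

(ii) Each branch of a solution with unimodular simple loops satisfies the assumptions of (i) for some $L$. Conversely, suppose that a branch has a definable wave function, and consider the class of its systems (\ref{fuchs}), indexed by $t\in T\setminus Z$. The cuts divide a triangle in $X$ into boundedly many parts, and on each part a section is a linear combination of the entries of $Y(\cdot,t)$. Thus condition (c) of Theorem~\ref{thmain} holds, and hence so does (M2).

For $1\le l\le n$, choose $t\notin Z$ so that $t_1,\dots,t_l$ are arbitrarily close to each other while the other cuts stay at a fixed distance. These $l$ points are then surrounded by gaps of arbitrarily large modulus. The monodromy around them is a fixed product of $M_1^{\pm1},\dots,M_l^{\pm1}$, so its eigenvalues are unimodular. Every simple closed curve enclosing $l$ poles is carried to this curve by a braid, and the braid replaces our solution by one of its branches. The claim follows.
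\end{proof}

\begin{rmk}
In the situation of (i), the polar sets $Z$ belong to a definable family. Consequently, on any complex line that is not contained in $Z$, the number of movable poles in $T$ is bounded in terms of $n$, $N$ and $L$ only. No genericity of the monodromy and no non-resonance condition is required.
\end{rmk}

\end{document}
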